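\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rne}{\operatorname{rne}}
\newcommand{\bas}{\operatorname{bas}}
\newcommand{\nrc}{\operatorname{nrc}}
\newcommand{\wan}{\operatorname{wan}}

\begin{document}

\title[Wandering components of generic automorphisms]{Wandering Fatou components of generic automorphisms of Stein manifolds with the density property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a generic automorphism of a Stein manifold with the density property, such as $\C^d$, $d\geq 2$, has infinitely many orbits of wandering Fatou components. They accumulate on the whole forward Julia set, and the chain-recurrent set has nonempty interior. This answers a question of Arosio and L\'arusson and shows that a generic automorphism is not chaotic on the complement of its basins. The proof rests on a piecewise M\"obius map with a wandering domain that survives every small holomorphic perturbation. The same map yields open sets of endomorphisms of $\mathbb P^d$ with wandering Fatou components.
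\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

\noindent
Let $X$ be a connected Stein manifold with the density property. Continuing work of Forn\ae ss and Sibony \cite{FS1997}, Arosio and L\'arusson described the Fatou set, Julia set, non-wandering set, and chain-recurrent set of a generic automorphism $f$ of $X$ \cite[Theorem 1]{AL2023}. Their description contains an undetermined term, the union $\nrc(f)$ of the non-recurrent Fatou components. They asked whether it can be nonempty \cite[Remark 1(4)]{AL2023}. It would have to be empty for their ideal picture to hold, in which $f$ is chaotic off the basins of its attracting and repelling cycles.

We show that for every $X$, the set $\nrc(f)$ is generically nonempty and the ideal picture fails. The following theorem adds these facts, in a stronger form, to the main theorem of \cite{AL2023}. Our notation is listed at the end of this section.

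\begin{theorem} \label{t:main}
Let $X$ be a Stein manifold with the density property. The automorphisms with a wandering Fatou component contain a dense open subset of $\Aut X$. For a generic automorphism $f$, the following hold.
\begin{enumerate}
\item[(a)] There are infinitely many distinct orbits of wandering Fatou components. In particular, $\nrc(f)\neq\varnothing$ and $\rne(f)\neq\bas(f)$.
\item[(b)] $J_f^+$ is the boundary of the union $\wan(f)$ of the wandering components.
\item[(c)] The open set $\wan(f)\cap\wan(f^{-1})$ lies in $C_f\setminus\Omega_f$ and its closure contains $J_f^*$. Hence $C_f$ has nonempty interior, $C_f\neq\Omega_f$, and $J_f$ is not a chain-recurrence class.
\item[(d)] $f$ is not chaotic on $X\setminus(\bas(f)\cup\bas(f^{-1}))$. This set has a nonempty open subset in which no automorphism near $f$ has a periodic point.
\end{enumerate}
\end{theorem}

The Fatou set of a generic $f$ equals $\rne(f)$ \cite[Theorem 1(c)]{AL2023}, so we need a wandering domain whose orbit stays bounded under all small perturbations. Most of the paper is devoted to constructing one.

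\begin{theorem} \label{t:model}
Let $d\geq 2$. There are a finite union $A\subset\C^d$ of disjoint closed polydiscs, an injective holomorphic map $F$ from a neighbourhood of $A$ into $\C^d$, an open polydisc $W\subset A\setminus F(A)$, and $\eta>0$ with the following properties.
\begin{enumerate}
\item[(a)] $F$ maps each component of $A$ onto a polydisc by a product of M\"obius maps. Both $A$ and $F(A)$ are polynomially convex.
\item[(b)] Let $G:A^\circ\to\C^d$ be holomorphic with $\lvert G-F\rvert\leq\eta$. Then for every $n\geq 0$, $G^n(W)$ is defined and is an open subset of a component $A_n$ of $A$. The sequence $(A_n)$ is independent of $G$ and is not eventually periodic, and $\operatorname{diam}G^n(W)\to 0$.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{c:endo}
Let $d\geq 2$.
\begin{enumerate}
\item[(a)] On a $d$-dimensional Oka-Stein manifold, every endomorphism in a dense open set has a wandering Fatou component.
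\item[(b)] For every sufficiently large $k$, there is a nonempty open set of endomorphisms of $\mathbb P^d$ of degree $k$, each with a wandering Fatou component.
\end{enumerate}
\end{corollary}

\begin{remark}
(1) Wandering components were constructed by Forn\ae ss and Sibony for an automorphism of $\C^2$ \cite{FS1998}, and by Astorg, Buff, Dujardin, Peters, and Raissy for an endomorphism of $\mathbb P^2$ \cite{ABDPR}. The closest earlier result is due to Berger and Biebler \cite{BB}, who found wandering components with bounded orbits for a locally dense set of real H\'enon maps. We know of no previous example of an open set of maps of any of these kinds with wandering components.

(2) Corollary \ref{c:endo}(a) answers the question about endomorphisms in \cite[Section 3]{AL2022} in dimension at least 2. Both parts of the corollary fail for $d=1$. For (b), this is Sullivan's theorem \cite{Sullivan}. As for (a), a wandering domain of a generic entire function would have bounded orbits \cite{AL2022}, which Prochorov, Rempe, and Waterman have recently ruled out \cite{PRW}.

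(3) The map $F$ is a reversible counter machine whose counters are the leading digits of the coordinates. It runs a program that simulates $F$ itself on a smaller scale. A perturbation damages each instruction, but in the same way whenever the instruction is used, so the program can make the errors cancel to first order. The simulated copy is then more accurate than the original. It simulates a third copy, and so on, and the orbit of $W$ descends through this hierarchy.

(4) Several ideas come from other fields. Reliability through self-simulation is due to G\'acs \cite{Gacs}; see also \cite{DRS}. Encoding machines in digits of coordinates goes back to Moore \cite{Moore}. Cancelling systematic errors by group averaging, and iterating the cancellation, are techniques of quantum control \cite{VK, KLV}. Lemma \ref{l:square} uses commutators as in the Solovay-Kitaev algorithm, and the lack of exact inverses that we meet in Section \ref{sec:words} also arises in \cite{BG}.

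(5) We do not settle the other main question of \cite{AL2023}, whether $J_f^*=J_f$ generically. See Section \ref{sec:open}.
\end{remark}

The following notation for an automorphism $f$ agrees with \cite{AL2023}. Genericity refers to the compact-open topology.
\begin{itemize}
\item $J_f^+$ is the complement of the set of normality of the forward iterates, convergence to infinity being allowed. The components of that set are the Fatou components. Also, $J_f=J_f^+\cap J_{f^{-1}}^+$, and $J_f^*$ is the closure of the set of saddle periodic points.
\item $\bas(f)$ is the union of the basins of the attracting cycles.
\item $\wan(f)$ is the union of the Fatou components that are not eventually periodic. It lies in $\nrc(f)$, the union of the components that contain no $\omega$-limit point of any of their points.
\item $\rne(f)$ is the set of points with a neighbourhood whose forward orbits under all automorphisms near $f$ lie in one compact set.
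\item $\Omega_f$ is the non-wandering set and $C_f$ the chain-recurrent set.
\item $\Delta(s)\subset\C^d$ is the open polydisc of radius $s$ about $0$, and $\mu_n$ is the group of $n$-th roots of unity. We use the maximum norm on $\C^d$.
\end{itemize}

\section{Preliminaries on machines}
\label{sec:machines}

\noindent
Fix $d\geq 2$ and an integer $m\geq 4$, to be chosen in Section \ref{sec:renorm}. Until the end of that section, a quantity is called \emph{bounded} if it has a bound depending only on $d$, and $C$ denotes such a bound. It is essential that $C$ depends neither on $m$ nor on the machines considered.

Put $q=2m(m+1)\prod_{k=1}^m(2^k-1)$ and $\Lambda=\mathbb Z[1/q]$. Let $\rho$ be a parameter. The \emph{letters} are the maps
\[ Q_\lambda(x)=\lambda x,\qquad N(x)=\frac{x}{1+x},\qquad T(x)=x+\rho,\qquad D(x)=\rho x, \]
where $\lambda\in\mu_m\cup\mu_{m+1}\cup\{2,q\}$, and their inverses. Words are read from right to left. The \emph{value} of a word $w$ is the composition of its letters, and $\bar w$ is the formal inverse of $w$. Conjugating by powers of $Q_q$, we see that for $t\in\Lambda$, the maps $T^t(x)=x+t\rho$ and $N^t(x)=x/(1+tx)$ are values of words without $D^{\pm1}$. On $\C^d$, each coordinate $z_i$ has its own parameter $\rho_i$.

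A \emph{machine} consists of finitely many \emph{states} and \emph{elements}. An element acts on one coordinate $z_i$, has states as its inputs and outputs, and is of one of the following \emph{types}:
\begin{itemize}
\item a given letter, with one input and one output;
\item a \emph{fork}, with one input and two outputs, marked $0$ and $+$;
\item a \emph{join}, with two inputs, marked $0$ and $+$, and one output.
\end{itemize}
Each state occurs at most once as an input and at most once as an output. A distinguished state $o$, the \emph{entrance}, is not an output. A machine, or a part of one, is \emph{reversed} by exchanging inputs with outputs and forks with joins, and inverting the letters.

A letter element has one \emph{edge}, from its input to its output, to which we assign the \emph{digit} $c=0$. A fork or join has one edge for each digit $c=0,1,2,\ldots$, passing through the state marked $0$ if $c=0$ and through the state marked $+$ otherwise. For an edge $e$, let $F_e$ be the map applying the letter to $z_i$, or the identity for a fork or join. The \emph{chart} $\chi_e$ replaces $z_i$ by $\rho_i(c+z_i)$ if the element is a fork, a join, or $D^{-1}$, and is the identity otherwise. We think of $\rho_i(c+z_i)$ as the digit $c$ lying on top of the data $z_i$.

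A \emph{frame} is a map $\psi(z)=(\psi_1(z_1),\ldots,\psi_d(z_d))$, where $\psi_i$ is holomorphic in $(z_i,\rho_i)$ near $(0,0)$, vanishes there, and $\partial\psi_i/\partial z_i$ is $\rho_i^{k_i}$ times a unit. The $k_i$ are its \emph{depths}. Compositions of frames are frames, and so are $\chi_e$ and $F_e\chi_e$. A \emph{path} from $(\sigma_0,\psi_0)$ to $(\sigma_n,\psi_n)$ is a sequence of edges $e_k:\sigma_k\to\sigma_{k+1}$ with frames $\psi_k,\phi_k$ such that
\begin{equation} \label{e:path}
\psi_k=\chi_{e_k}\phi_k,\qquad \psi_{k+1}=F_{e_k}\psi_k.
\end{equation}
Its depth is the largest depth of the $\psi_k$. A path may be precomposed with any frame, and it may be run backwards in the reversed machine.

We shall use the following routines.

\smallskip\noindent
\emph{Storing and fetching.} Given states $\sigma_0,\ldots,\sigma_n$, take joins $J_0,\ldots,J_n$ on $z_i$. Lead $\sigma_c$ through $D$ to input $0$ of $J_c$, and lead the output of $J_c$ through $T$ to input $+$ of $J_{c-1}$. From $\sigma_c$ we reach the output of $J_0$ with the digit $c$ \emph{stored} on top of $z_i$. The reverse routine \emph{fetches} the digit. Both have depth 1, whatever $n$ is.

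\smallskip\noindent
\emph{Transfers.} To transfer the value of one digit to another that is initially zero, enter a join on the receiving digit through input $0$ and go on to a fork on the giving digit. Output $0$ is the exit. Output $+$ leads back to input $+$ through $T^{-1}$ on the giving digit and $T$ on the receiving digit. Other operations may be inserted in this loop. Together with $D^{\pm1}$, a transfer moves the top digit of one coordinate to another.

\smallskip\noindent
\emph{Counters.} To \emph{conjugate} an element by a routine is to put a copy of the routine before each input and a copy of its reverse after each output. Conjugating by a routine that moves the overlying digits to another coordinate, we can increment, decrement, fork on, or join on any of the top $k$ digits of $z_i$. These digits thus serve as counters. The data of the other coordinate is not read, and is restored afterwards.

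\smallskip\noindent
\emph{Computable bijections.} By Morita \cite{Morita}, for every computable $g:\N^3\to\N^3$ there is a reversible counter machine taking $(n,0)$ to $(n,g(n))$, whose auxiliary counters start and end at zero. If $g$ is bijective, we run this machine, exchange the two triples, and run the machine for $g^{-1}$ backwards, as in \cite{Bennett}. This computes $g$ in place. A reversible counter machine is put in our format by performing each zero test twice, first in a fork and then in a join.

\smallskip
A \emph{simulation} of a machine $M'$ by a machine $M$ consists of the following data.
\begin{itemize}
\item For each state $\sigma$ of $M'$, a state $\hat\sigma$ of $M$ and a frame $\kappa_\sigma$, whose depths do not depend on $\sigma$.
\item For each edge $e:\sigma\to\sigma'$ of $M'$, a nonempty path $\hat e$ in $M$ from $(\hat\sigma,\kappa_\sigma\chi_e)$ to $(\hat\sigma',\kappa_{\sigma'}F_e\chi_e)$.
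\item An \emph{entrance path} from the entrance of $M$, with some frame $\alpha$, to $(\hat o,\kappa_o\alpha')$, where $o$ is the entrance of $M'$ and $\alpha'$ is a frame. We say that it has the form $\alpha\rightsquigarrow\alpha'$.
\end{itemize}
We require these paths to have bounded depth. We also require a number $c_0$, which may depend on the simulation, such that no digit in $\hat e$ exceeds both $c_0$ and the digit of $e$.

Let $\pi_c$ be the frame that replaces $z_1$ by $\rho_1(c+z_1)$.

\begin{lemma} \label{l:universal}
There is a machine $U$ that simulates every machine $M$. The entrance path has the form $\pi_p\rightsquigarrow\pi_p\pi_0$, where $p\in\N$ depends on $M$, and contains both $D$ and $D^{-1}$ acting on $z_1$.
\end{lemma}

\begin{proof}
Take one element of each type on each coordinate, and number their inputs and outputs by positive integers. Let $(\theta_p)_{p\in\N}$ be an effective enumeration of the finitely supported permutations of $\N^2$. Keep $k$ counters $(j,n,p,0,\ldots,0)$ on $z_1$, enough to compute the bijection $(j,n,p)\mapsto(\theta_p(j,n),p)$. The number $k$ is an absolute constant.

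From a base state, $U$ fetches $j$, goes to input number $j$, passes through that element, stores the number of the output reached, applies the bijection, and returns to the base state. The chosen elements that act on $z_1$ are conjugated by the routine that moves the remaining $k-1$ counters to $z_2$, so that they act on the data.

From its entrance, with a digit $p$ on $z_1$, the machine applies $D^{-1}D$ and adds $k$ zero digits. By a transfer with an extra increment, it produces the digits $(0,p,0,\ldots,0,p,0)$. It then enters the storing routine as if from an output numbered $0$. The last two digits are henceforth part of the data.

Given $M$, number its elements. Code a state by $(j,n)$ if it is the input of element $n$ corresponding to input $j$ of $U$, and code the other states by distinct unused pairs. Choose $p$ so that $\theta_p$ takes $(0,0)$ to the code of the entrance, and takes $(j',n)$ to the code of the output of element $n$ corresponding to output $j'$ of $U$. This is possible because the prescribed map is injective. Let $\hat\sigma$ be the base state, and let $\kappa_\sigma$ put the counters, holding the code of $\sigma$ and $p$, on top of $z_1$. One turn of the loop simulates one edge, with depth at most $k+2$. Only finitely many computations of the bijection occur, so $c_0$ exists.
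\end{proof}

A superscript $(2)$ will indicate that each $\rho_i$ has been replaced by $\rho_i^2$.

\begin{lemma} \label{l:square}
There is a machine $M_0$ that simulates $U$ in the following modified sense. We have $\kappa_\sigma=\id$, the entrance path has the form $\id\rightsquigarrow(\rho_1z_1,\ldots,\rho_dz_d)$, and $\hat e$ leads from the frame $\chi_e^{(2)}$ to $\tilde F_e\chi_e^{(2)}$. Here $\tilde F_e=F_e^{(2)}$, except for the letters $T^{\pm1}$, for which $\tilde F_e=F_e^{(2)}+O(\lvert\rho\rvert^m)$ near the origin.
\end{lemma}

\begin{proof}
In $U$, replace $D^{\pm1}$ by $D^{\pm2}$, conjugate each fork and join by $D^{-1}$, and add a new entrance that applies $D$ to each coordinate. It remains to replace $T$ by a word without $D^{\pm1}$ whose value is $x+\rho^2+O(\rho^m)$.

Put $\rho=s^2$ and use the variable $x/s$. Then $T^t$ and $N^t$ have the matrices $I+ts\mathsf e$ and $I+ts\mathsf f$, where $\mathsf e,\mathsf f,\mathsf h$ is the standard basis of $\mathfrak{sl}_2$. Let $\Gamma\subset SL_2(\Lambda[s])$ be the group of matrices congruent to $I$ modulo $s$ with even diagonal entries and odd off-diagonal entries. An element of $\Gamma$ congruent to $I$ modulo $s^k$ equals $I+s^kY$ modulo $s^{k+1}$, with $Y\in\Lambda\mathsf e+\Lambda\mathsf f$ for odd $k$ and $Y\in\Lambda\mathsf h$ for even $k$. We have $[\mathsf e,\mathsf f]=\mathsf h$, $[\mathsf h,\mathsf e]=2\mathsf e$, $[\mathsf h,\mathsf f]=-2\mathsf f$, and $\frac12\in\Lambda$. By induction on $k$, every such $Y$ is attained by a product of iterated commutators of the $T^t$ and $N^t$. These maps therefore generate an $s$-adically dense subgroup of $\Gamma$. Finally, $x+\rho^2$ has the matrix $I+s^3\mathsf e\in\Gamma$.
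\end{proof}

We now describe perturbations to first order. Let $\m$ be the maximal ideal of $\C[[z,\rho]]$ and put $\varrho=\rho_1\cdots\rho_d$. A \emph{field} is a formal vector field in $z$ with coefficients in $\varrho^{-C}\C[[z,\rho]]$, and a \emph{scalar} is an element of $\varrho^{-C}\C[[\rho]]$. We write $v\equiv0$ if the coefficients of $v$ lie in $\varrho^{-C}\m^m$. Pullback $\phi^*v=(d\phi)^{-1}v\circ\phi$ by a frame of bounded depth preserves fields and the relation $\equiv$, and does not mix components.

A \emph{noise} on a machine assigns a field $v_e$ to each edge. The \emph{error} of the path \eqref{e:path} is
\[ \Err=\sum_k\phi_k^*v_{e_k}. \]
Given $i$, fields $\xi_\sigma$ with only an $i$-th component, and a scalar $t$, put
\begin{equation} \label{e:trivial}
\delta_e(\xi,t)=(F_e\chi_e)^*\xi_{\sigma'}-\chi_e^*\xi_\sigma+t\,\chi_e^*\Big((dF_e)^{-1}\frac{\partial F_e}{\partial\rho_i}\Big)
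\end{equation}
for $e:\sigma\to\sigma'$. This is the noise caused by changing coordinates by $\id+\xi_\sigma$ and changing $\rho_i$ by $t$.

A field or scalar is \emph{controlled} if it depends linearly on the noise and, for every $k$, has coefficients in $\varrho^{-C}\m^k$ whenever the noise does (with a possibly larger $C$).

\section{Self-correcting words}
\label{sec:words}

\noindent
In this section there is one variable $x=z_i$, with parameter $\rho=\rho_i$. The other parameters are treated as scalars. Write $\partial=\partial/\partial x$ and $E=x\partial$, and let $\Pi_k$ extract from a field its term in $x^k\partial$. On that term, $Q_\lambda^*$ acts as $\lambda^{k-1}$.

For $t\in\Lambda$, the word $\beta_t=T^{-t}DN$ has depth 1 and satisfies
\[ \beta_t^*E=\big(x(1+x)-t(1+x)^2\big)\partial. \]
For $n=m$ or $m+1$, we have $\sum_{\zeta\in\mu_n}Q_\zeta^*\equiv n\Pi_1$, and therefore
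\begin{equation} \label{e:average}
\sum_{\zeta,\zeta'\in\mu_n}(Q_\zeta\beta_tQ_{\zeta'})^*\equiv n^2(1-2t)\Pi_1.
\end{equation}
Let $\Psi$ be the list of the words $Q_\zeta\beta_1Q_{\zeta'}$ and $Q_\zeta Q_{\zeta'}$ with $\zeta,\zeta'\in\mu_m$, omitting $Q_1Q_1$. Then
\begin{equation} \label{e:minus}
1+\sum_{\psi\in\Psi}\psi^*\equiv0.
\end{equation}

\begin{proposition} \label{p:words}
For each letter $s$ there is a nonempty word $w_s$ with value $s$, forming a path of bounded depth from $\chi_s$, such that the following holds. Suppose that every occurrence of a letter $s$ carries the same noise $u_s$, a field in $x$. Then there are a controlled field $\xi$ in $x$ and a controlled scalar $t$ such that the error of $w_s$ is $\equiv\delta_s(\xi,t)$ for every $s$.
\end{proposition}

\begin{proof}
Call a word \emph{admissible} if it is a path from the identity frame, and a \emph{relator} if in addition its value is the identity. For admissible words,
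\[ \Err(w'w)=\Err(w)+w^*\Err(w'). \]
If $Y$ is a field depending linearly on the noise, write $Y\sim0$ if $Y\equiv\Err(R)$ for a relator $R$ of bounded depth that does not depend on the noise.

\smallskip\noindent
{\it Step 1. Operations that preserve $Y\sim0$.} Concatenating relators adds their errors without increasing the depth. Let $Y\equiv\Err(R)$ and put $Y_0=\sum_{\psi\in\Psi}\Err(\bar\psi\psi)$, so $Y_0\sim0$. By \eqref{e:minus}, the product of the relators $\bar\psi R\psi$, $\psi\in\Psi$, has error $\equiv Y_0-Y$. The case $Y=2Y_0$ gives $-Y_0\sim0$. Hence $-Y\sim0$ in general.

Since $\psi^*Y\equiv\Err(\bar\psi R\psi)-\Err(\bar\psi\psi)$, we may now apply to $Y$ any integer combination of pullbacks by admissible words of depth at most 1. This increases the depth of the relator by a bounded amount, however many terms the combination has. Each conclusion below involves a bounded number of successive operations of this kind.

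By \eqref{e:average}, we may apply $c\Pi_1$ for any $c\in\Lambda$. Let $B=Q_q^*+(Q_q^{-1})^*$. The operator $\prod_{l=1}^m(1+q^{2l}-q^lB)$ annihilates $x^k\partial$ for $k<m$, $k\neq1$. It has the form $1-qP(B)$ for an integer polynomial $P$. Thus
\[ q^{-j}\equiv P(B)^j(1-\Pi_1)+q^{-j}\Pi_1. \]
So we may apply any polynomial over $\Lambda$ in the pullbacks by letters other than $D^{\pm1}$. The eigenvalues $2^{k-1}$, $0\leq k<m$, of $Q_2^*$ have invertible differences in $\Lambda$, so these operators include every $\Pi_k$, modulo $\equiv$. Applying $T^*-1$, $D^*$, and $\frac12\Pi_1N^*$ in turn, we see that for a scalar $\tau$,
\begin{equation} \label{e:shift}
\tau E\sim0\iff\tau\rho\,\partial\sim0\iff\tau\partial\sim0.
\end{equation}
In particular, $\tau\rho E\sim0$ implies $\tau E\sim0$.

Finally, if admissible words $w,w'$ of bounded depth have the same value, then
\[ \Err(w)-\Err(w')=\Err(\bar w'w)-\Err(\bar w'w')\sim0. \]

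\smallskip\noindent
{\it Step 2. Normalisation.} Write $Q=Q_2$ and consider, modulo $\equiv$, the operators
\[ L=Q^*(1+T^*)-1,\qquad L'=Q^*-1-N^*. \]
They are triangular with respect to the degree $k$ in $x$, with diagonal entries $2^k-1$ and $2^{k-1}-2$ respectively. In each case the differences of the entries are units in $\Lambda$. So the space is the direct sum of the kernel and the image, and both projections, as well as the inverse on the image, are polynomials in the operator over $\Lambda$. The kernel of $L$ consists of the scalar multiples of $\partial$, and that of $L'$ of the scalar multiples of $x^2\partial$.

By the chain rule, subtracting $\delta_s(\xi,t)$ from each $u_s$ does not change the error of any relator. We first choose $\xi$ so that after the subtraction, $u_Q$ is a scalar multiple of $E$. Since $N^*E-E=x^2\partial$, adding a scalar multiple of $E$ to $\xi$ puts $u_N$ in the image of $L'$. We then choose $t$ to put $u_T$ in the image of $L$. Neither of these two choices disturbs the earlier ones. They are made by applying the above operators and extracting coefficients, so $\xi$ and $t$ are controlled.

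\smallskip\noindent
{\it Step 3. After normalisation, $u_s\sim0$ for every letter $s$.} For $S=Q_\lambda$ or $D$, write $\Pi_1u_S=\tau_SE$. The relation $QS=SQ$ gives $(1-Q^*)u_S\sim0$, so $u_S-\tau_SE\sim0$.

The relation $QT=T^2Q$ gives $\tau_Q\rho\,\partial-Lu_T\sim0$. Projecting to the kernel and the image of $L$ and using \eqref{e:shift}, we get $u_Q\sim0$ and $u_T\sim0$. Next, $NQ=QN^2$ gives $L'u_N\sim0$, so $u_N\sim0$. The relation $Q_qT=T^qQ_q$ gives $\tau_{Q_q}\rho\,\partial\sim0$. For $\zeta\in\mu_n$, $n\in\{m,m+1\}$, the relation $Q_\zeta^n=\id$ gives $n\tau_{Q_\zeta}E\sim0$. Using the relators $ss^{-1}$ for the inverses, we obtain $u_s\sim0$ for all $s\neq D^{\pm1}$.

The last relation is
\[ Dh=TN^{-1}T^{-1}D,\qquad\text{where}\quad h=NTN^{-1}=\frac{(1-\rho)x+\rho}{1+\rho-\rho x}. \]
It gives $\tau_D(h^*E-E)\sim0$. As $\Pi_1(h^*E-E)=-2\rho^2E$, it follows from \eqref{e:shift} that $u_D\sim0$. The relator $D^{-1}D$ has error $u_D+u_{D^{-1}}$, so $u_{D^{-1}}\sim0$ too.

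\smallskip
To finish, choose relators $R_s$ whose errors are $\equiv$ minus the normalised $u_s$. Put $w_s=sR_s$ for $s\neq D^{-1}$, and $w_{D^{-1}}=R_{D^{-1}}D^{-1}$.
\end{proof}

\section{Self-correcting machines}

\noindent
In a machine, different occurrences of a letter have unrelated noise, the noise depends on all the coordinates, and the elements that steer the computation are noisy as well. We remove these difficulties one coordinate at a time, using a version of Prouhet's classical partition.

\begin{lemma} \label{l:prouhet}
Let $S_0,S_1$ be finite sets of coprime cardinalities greater than 1. There is a sequence $\gamma_0,\ldots,\gamma_{2n}$, with $\gamma_k\in S_\nu$ when $k$ has parity $\nu$, such that for every polynomial $P$ of degree less than $m$, the sum of $P(k)$ over those $k$ of parity $\nu$ with $\gamma_k=\gamma$ is independent of $\gamma\in S_\nu$.
\end{lemma}

\begin{proof}
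Choose $n$ so that $\lvert S_0\rvert^m$ divides $n+1$ and $\lvert S_1\rvert^m$ divides $n$. Cutting the even and the odd indices into blocks, we need only colour $0,\ldots,s^m-1$ with $s$ colours so that the colour classes have equal power sums in degrees less than $m$. Let the colour $c(l)$ be the sum of the base $s$ digits of $l$, modulo $s$. If $\zeta^s=1\neq\zeta$, then
\[ \sum_l\zeta^{c(l)}Z^l=\prod_{j<m}\sum_{c<s}\zeta^cZ^{cs^j} \]
vanishes to order $m$ at $Z=1$, as required.
\end{proof}

\begin{proposition} \label{p:machines}
For every machine $M$ and index $i$, there is a machine $M^\sharp$ simulating $M$, with an entrance path of the form $\id\rightsquigarrow\id$, such that the following holds. For every noise on $M^\sharp$, there are controlled $\xi_\sigma$ and $t$ such that for each edge $e$ of $M$, the $i$-th component of the error of $\hat e$ is $\equiv\delta_e(\xi,t)$.
\end{proposition}

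\begin{proof}
Write $x=z_i$, let $y=z_j$ be another coordinate, and let $w$ denote the remaining ones. We consider only the $x$-components of fields. We modify $M$ in three steps. Certain elements acting on $x$ will be called \emph{active}. In Steps 1 and 2, the inactive elements touch $x$ only to park digits on it during counter operations. Hence a path between consecutive active elements is independent of the $x$-component of the frame and restores it.

\smallskip\noindent
{\it Step 1. Uniform noise on the active elements.} At every state of $M$, insert the identity letter $Q_1$ on $x$. Declare all letters on $x$ active. Replace each fork or join on $x$ by the same element on a counter $c_1$, conjugated by the following routine. The routine starts with $x$ in a frame $\rho_i(c+\phi)$.
\begin{enumerate}
\item Put three zero counters $c_1,c_2,c_3$ on $y$.
\item Transfer the digit $c$ from $x$ to $c_1$, and apply $D^{-1}$ to $x$.
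\item For $c_2=0,\ldots,c$ and each $\psi\in\Psi$, apply $T^{c_2}D\psi$ to $x$, pass through a fork on $x$ followed by a join on $c_2$, and apply $\bar\psi D^{-1}T^{-c_2}$ to $x$.
\end{enumerate}
The loop in (3) is run by a transfer from $c_1$ to $c_2$, followed by a transfer back. The powers $T^{\pm c_2}$ are run by transfers from $c_2$ to $c_3$ and back. The letters and forks on $x$ used in (2) and (3) are active, and so are their reverses, except for those inside counter operations. Finally, replace each active letter $s$ by the word $w_s$ of Proposition \ref{p:words}, all of whose letters are active.

Suppose that the noise vanishes on the inactive elements and is \emph{uniform} on the active ones, meaning that it is a field in $x$ alone, depending only on the type of the element and the digit. Let $v_l$ be the noise of an active fork at the digit $l$. By \eqref{e:minus}, the active forks of the routine contribute
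\[ \phi^*\sum_{l=0}^c\Big(1+\sum_{\psi\in\Psi}\psi^*\Big)v_l\equiv0. \]
The same holds for the active joins of the reverse routine. Along the path replacing an edge $e$, the values of the words $w_s$ compose to the $x$-component of $F_e$. By Proposition \ref{p:words} and the chain rule, the total error is $\equiv\delta_e(\xi,t)$, with the same $\xi$ at all states.

\smallskip\noindent
{\it Step 2. Arbitrary noise on the active elements.} Apply Lemma \ref{l:prouhet} to $\mu_m$ and $\mu_{m+1}$ to get $\zeta_0,\ldots,\zeta_{2n}$. Replace each active element, of type $s$ say, by a chain of \emph{calls}, numbered $k=0,\ldots,2n$, alternately to $s$ and to its reverse. For each type $s$, keep only two active elements: one shared by all the even calls, and a reversed one shared by all the odd calls. Before call $k$, store on $y$ a number identifying the original element, multiply $y$ and $w$ by $\zeta_k$, and store $k$ on $y$. After the call, reverse these operations. This is done at each input and output of a shared element, so the calls are merged by storing and separated by fetching.

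During call $k$, the other coordinates are $\rho_j(k+\zeta_ky')$ and $\zeta_kw'$, with $y',w'$ independent of $k$. For any field $v$, the expression $v(x,\rho_j(k+y'),w')$ is, modulo $\equiv$, a polynomial in $k$ of degree less than $m$. By Lemma \ref{l:prouhet}, there is a field $\tilde v$ such that
\[ \sum_{k\text{ even}}v\big(x,\rho_j(k+\zeta_ky'),\zeta_kw'\big)\equiv\sum_{\zeta\in\mu_m}\tilde v(x,\zeta y',\zeta w')\equiv m\,\tilde v(x,0,0). \]
The odd calls are treated in the same way. All calls of one parity in a chain use the same edge and the same frame in $x$. Hence an arbitrary noise on the shared active elements has, modulo $\equiv$, the same effect as a controlled uniform noise in Step 1.

\smallskip\noindent
{\it Step 3. Noise on the inactive elements.} Let $\Theta$ be the inactive part of the machine of Step 2. Call the inputs and outputs of the active elements \emph{ports}. Apply Lemma \ref{l:prouhet} to the two sets of words $Q_\zeta\beta_{1/2}Q_{\zeta'}$, with $\zeta,\zeta'\in\mu_m$ and with $\zeta,\zeta'\in\mu_{m+1}$, to get $\gamma_0,\ldots,\gamma_{2n}$, for a new $n$.

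The machine $M^\sharp$ consists of the active elements, one copy of $\Theta$, one copy of its reverse $\bar\Theta$, and connecting elements at each port. A trip through $\Theta$ from one port to the next is replaced by trips $k=0,\ldots,2n$, alternately forwards through $\Theta$ and backwards through $\bar\Theta$. Before trip $k$, the connecting elements apply $\gamma_k$ to $x$ and store $k$ on $x$. After it, they fetch $k$ and apply $\bar\gamma_k$. At the initial port, storing merges $k=0$, coming from the active element, with the other even $k$. At the final port, fetching sends $k=2n$ on to the next active element and the other even $k$ towards $\bar\Theta$.

All the forward trips use the same edges, and the same frames in $y$ and $w$. Let $u$ be the error of such a trip when the frame in $x$ is the identity. If the frame in $x$ at the ports is $\psi$, then trip $k$ has error $\psi^*\gamma_k^*u_k$, where
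\[ u_k=\rho_i^{-1}u(\rho_i(k+x),y,w). \]
Modulo $\equiv$, this is a polynomial in $k$ of degree less than $m$. By Lemma \ref{l:prouhet} and \eqref{e:average} with $t=\frac12$, the errors of the forward trips have sum $\equiv0$. So do those of the backward trips.

The connecting elements at a port $\omega$ act only on $x$, and always traverse the same edges. Their total error is therefore $\psi^*B_\omega$, where $\psi$ is now the full frame with which the machine of Step 2 visits $\omega$, and $B_\omega$ is a controlled field depending only on $\omega$. We charge this error to the adjacent active element. That is, for an active edge $e:\omega\to\omega'$, we replace $v_e$ by $v_e+\chi_e^*B_\omega+(F_e\chi_e)^*B_{\omega'}$. Steps 1 and 2 apply to this noise and give $\xi$ and $t$.

It remains to specify the simulation. For a state $\sigma$ of $M$, consider the first call arising from the identity letter inserted at $\sigma$. Let $\hat\sigma$ be the input of the active element called, and let $\kappa_\sigma$ be the frame with which it is reached from $(\sigma,\id)$. The depths of $\kappa_\sigma$ do not depend on $\sigma$. The path $\hat e$ includes the connecting elements at its last port but not those at its first. So its error is $\equiv\delta_e((\xi_\sigma),t)$, where
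\[ \xi_\sigma=\xi+\kappa_\sigma^*B_{\hat\sigma}. \]
The old entrance is a state of $\Theta$ that is not an output. We lead a new entrance to it through the word $T^{2n}D\gamma_{2n}$ on $x$. This gives an entrance path of the form $\id\rightsquigarrow\id$.

Each step adds a bounded amount to the depth. The counters $c_1,c_2,c_3$ and the digits tested by active elements never exceed the digit of $e$, and all other digits come from a fixed finite set.
\end{proof}

\section{Renormalisation}
\label{sec:renorm}

\noindent
Let $U$ and $M_0$ be as in Lemmas \ref{l:universal} and \ref{l:square}. For $l=1,\ldots,2d$, let $M_l=M_{l-1}^\sharp$, formed with the index $i$ congruent to $l$ modulo $d$. We obtain a closed chain of $2d+2$ simulations
\begin{equation} \label{e:chain}
U\to M_{2d}\to\cdots\to M_1\to M_0\to U,
\end{equation}
in which each machine simulates the next. Let $p$ be the number given by Lemma \ref{l:universal} for $M_{2d}$. Choose $c_0$ that works for all these simulations and exceeds the digits in their entrance paths. Discard all edges with digits greater than $c_0$. Finitely many edges remain, and their simulating paths use only remaining edges.

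Now let $r>0$ be small and give the parameters numerical values with $r^2\leq\lvert\rho_i\rvert\leq r$. For $\frac14\leq b\leq\frac12$, a \emph{$b$-perturbation} of a machine at scale $r$ is a family of holomorphic maps
\[ G_e:\chi_e(\Delta(r^b))\to\C^d. \]
It has \emph{accuracy} $(a_1,\ldots,a_d)$ if the $k$-th component of each $G_e-F_e$ has modulus at most $r^{a_k}$. We write $G_{\hat e}$ for the composition along the path $\hat e$. Put $\epsilon=1/(8d+8)$.

\begin{lemma} \label{l:step}
There is an integer $C_0\geq10$, depending only on $d$, such that the following holds for all sufficiently small $r$. Let $M\to M'$ be one of the simulations in \eqref{e:chain} other than the last, and let $b'=b+\epsilon\leq\frac12$. Let $G$ be a $b$-perturbation of $M$ with accuracy $(a_k)$, where $a=\min a_k\geq2C_0$. Then there are a $b'$-perturbation $G'$ of $M'$, with parameters $\rho'$ satisfying $\lvert\rho'-\rho\rvert\leq r^{a-C_0}$, and holomorphic maps $H_\sigma$, such that
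\[ G_{\hat e}H_\sigma=H_{\sigma'}G'_e \]
on the domain of $G_e'$ for each edge $e:\sigma\to\sigma'$. Moreover:
\begin{enumerate}
\item[(a)] $G'$ has accuracy $a_k'=\min(a_k,2a)-C_0$.
\item[(b)] If $M=M'^\sharp$, formed with the index $i$, then $a_i'$ may be replaced by $\min(\epsilon m,2a)-C_0$.
\item[(c)] If the entrance path has the form $\alpha\rightsquigarrow\alpha'$ and $z\in\Delta(2r^{b'})$, then $G$ takes $\alpha(z)$ along it to a point $H_o(z')$ with $\lvert z'-\alpha'(z)\rvert\leq r^{a-C_0}$.
\end{enumerate}
The same holds for the last simulation, except that $\rho_k'=\rho_k^2$ and $a_k'=\min(a,m)-C_0$.
\end{lemma}

\begin{proof}
Let $K$ denote constants that may depend on $m$ and the machines, but not on $r$ or $G$. For small $r$, such a factor is absorbed by increasing an exponent $C$ by 1.

A component of a frame has the form $\psi_i(0)+\rho_i^{k_i}\tilde\psi_i(z_i,\rho_i)$, where $\tilde\psi_i(\cdot,\rho_i)$ is univalent on a fixed disc, with distortion at most $K$. We may therefore write
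\[ G_e\chi_e=F_e\chi_e\circ(\id+v_e), \]
where the $k$-th component of $v_e$ is at most $r^{a_k-C}$ on $\Delta(r^b)$. Along a path \eqref{e:path},
\[ G_{e_k}\psi_k=\psi_{k+1}\circ\phi_k^{-1}(\id+v_{e_k})\phi_k. \]
Since $\lvert\rho\rvert\leq r$, we have $\phi_k(\Delta(4r^{b'}))\subset\Delta(Kr^{b'})\subset\Delta(r^b/2)$. The depth is bounded, so on $\Delta(4r^{b'})$,
\[ \phi_k^{-1}(\id+v_{e_k})\phi_k=\id+\phi_k^*v_{e_k}+O(r^{2a-C}). \]
We compose at most $K$ such maps. By the Cauchy estimates, the composition is defined on $\Delta(3r^{b'})$, and there
\begin{equation} \label{e:linear}
G_{e_{n-1}}\cdots G_{e_0}\psi_0=\psi_n\circ\big(\id+\Err(v)+O(r^{2a-C})\big).
\end{equation}
The $k$-th component of $\Err(v)$ is at most $r^{a_k-C}$. Taking $H_\sigma=\kappa_\sigma$, we obtain everything except (b). For the last simulation, we also use the estimate for $\tilde F_e$ in Lemma \ref{l:square}.

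For (b), split $v$ into its Taylor polynomial $v^0$ of degree less than $m$ and a remainder. On $\Delta(Kr^{b'})$ the remainder is $O(r^{a+\epsilon m-C})$, and so is its contribution to \eqref{e:linear}. Apply Proposition \ref{p:machines} to each of the finitely many noises that consist of one monomial field, of degree $l<m$, on one edge. Truncate the resulting $\xi_\sigma$ and $t$, modulo $\equiv$, to polynomials divided by $\varrho^C$. Being controlled, they are $O(r^{b'l-C})$ on $\Delta(Kr^{b'})$. The $i$-th component of $\Err-\delta_e(\xi,t)$ is now a convergent series in $\varrho^{-C}\m^m$, so it is $O(r^{b'm-C})$ there.

The coefficient of this monomial in $v^0$ is at most $r^{a-bl-C}$. Summing over the monomials, we get $\xi_\sigma$ and $t$ of size at most $r^{a-C}$ such that the $i$-th component of $\Err(v)-\delta_e(\xi,t)$ is $O(r^{a+\epsilon m-C})$.

Put $H_\sigma=\kappa_\sigma\circ(\id+\xi_\sigma)$, let $\rho_i'=\rho_i+t$, and leave the other parameters unchanged. Then $G_e'=H_{\sigma'}^{-1}G_{\hat e}H_\sigma$ is defined on the required polydisc. By \eqref{e:trivial}, these changes remove $\delta_e(\xi,t)$ from \eqref{e:linear}, up to $O(r^{2a-C})$. They involve only the $i$-th coordinate, so the estimates for the other components remain valid. So does (c).
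\end{proof}

\begin{proof}[Proof of Theorem \ref{t:model}]
{\it Step 1. Choice of constants.} Put
\[ C_1=(d+1)C_0,\qquad a_0=10C_1,\qquad m=4a_0/\epsilon. \]
This is legitimate because $C_0$ does not depend on $m$. The machines are now fixed, and we take $r$ sufficiently small.

Start with a $\frac14$-perturbation of $U$ of accuracy $a_0$ in every component, and apply Lemma \ref{l:step} along \eqref{e:chain}. During the first $d+1$ simulations, all accuracies remain at least $a_0-C_1$, and (b) applies once to each component. Afterwards all accuracies are at least
\[ 2(a_0-C_1)-C_1=2a_0-3C_1. \]
In the same way, they are at least $4a_0-9C_1$ after the next $d$ simulations, and at least $4a_0-10C_1\geq2a_0$ after the last. By then $b=\frac12$. The result is thus a $\frac14$-perturbation of $U$ at scale $r^2$, again of accuracy $a_0$.

Let $r_j=r^{2^j}$ and start with $\rho_i=r^{3/2}$. Each round squares $\lvert\rho_i\rvert$ up to a factor between $\frac12$ and $2$. Hence $\log\lvert\rho_i\rvert/\log r_j$ changes in round $j$ by at most $2^{-j}/\lvert\log r\rvert$, and stays close to $\frac32$. We can therefore iterate. Every $\frac14$-perturbation $G=G_0$ of $U$ of accuracy $a_0$ gives rise to such perturbations $G_j$ at all the scales $r_j$.

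\smallskip\noindent
{\it Step 2. The map $F$.} Number the states of $U$ and attach to state $\sigma$ the unit polydisc centred at $(3\sigma,0,\ldots,0)$. For each edge $e:\sigma\to\sigma'$, place the closure of $\chi_e(\Delta(r^{1/4}))$ in the polydisc of $\sigma$, and map it by $F_e$ into the polydisc of $\sigma'$. This defines $A$ and $F$.

Two edges with the same source, or the same target, belong to one fork or join and have different digits. So the pieces are disjoint, and so are their images. Within the polydisc of one state, each of $A$ and $F(A)$ is a product of finite unions of disjoint closed discs. Different states have disjoint projections to the first coordinate. This proves (a).

Let $\eta=r^{a_0}$, so a map $G$ as in (b) is a perturbation to which Step 1 applies. Put $W_j=\pi_p(\Delta(r_j^{1/2}))$, formed with the parameters of $G_j$ and located at the entrance. Let $W=W_0$. It does not meet $F(A)$, because the entrance is not an output.

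\smallskip\noindent
{\it Step 3. The orbit of $W$.} Apply Lemma \ref{l:step}(c) along \eqref{e:chain}, starting with $G_j$ and a point $\pi_p(z)\in W_j$. The first entrance path turns this point into $\pi_p\pi_0(z)$, the next $2d$ leave it unchanged, and the last multiplies its coordinates by the $\rho_i$, all up to $O(r_j^{10})$. The result is
\[ \pi_p^{(2)}(\rho_1z_1,\ldots,\rho_dz_d)+O(r_j^{10}). \]
With the parameters of $G_{j+1}$, it lies in $\pi_p(\Delta(2r_{j+1}^{3/4}))\subset W_{j+1}$.

Let $\mathcal H_j:W_j\to A$ be the composition of the maps $H_\sigma$ from level $j$ down to level $0$. The relations $G_{\hat e}H_\sigma=H_{\sigma'}G_e'$ show that $G$ takes $\mathcal H_j(W_j)$ into
\[ \mathcal H_{j+1}\pi_p(\Delta(2r_{j+1}^{3/4})) \]
along a nonempty sequence of edges $I_j$ that does not depend on $G$. Thus all iterates of $G$ are defined on $W$ and follow the itinerary $I_0,I_1,I_2,\ldots$. By the proof of Lemma \ref{l:step}, the orbits stay in the sets $\chi_e(\Delta(r^{1/4}/2))$, where $G$ is locally biholomorphic by the Cauchy estimates. So each $G^n(W)$ is open.

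The maps $G^n\mathcal H_j\pi_p$ take $\Delta(r_j^{1/2})$ into $A$. By the Cauchy estimates, the images of $\Delta(2r_j^{3/4})$ have diameter $O(r_j^{1/4})$, uniformly in $n$. Hence $\operatorname{diam}G^n(W)\to0$.

\smallskip\noindent
{\it Step 4. The itinerary is not eventually periodic.} For a finite sequence of edges, let $\nu$ be the number of letters $D$ on $z_1$ minus the number of letters $D^{-1}$ on $z_1$. Along a path, $\nu$ is the change in the first depth. Since the depths of $\kappa_\sigma$ do not depend on $\sigma$, we have $\nu(\hat e)=\nu(e)$ for every simulation in \eqref{e:chain} but the last, for which $\nu(\hat e)=2\nu(e)$.

The entrance path of $U$ has edges with $\nu=1$ and with $\nu=-1$. So $I_j$ contains segments with $\nu=2^j$ and with $\nu=-2^j$. In an eventually periodic sequence, segments of length $n$ have $\nu=cn+O(1)$ for a constant $c$, so $\nu$ cannot take arbitrarily large values of both signs.
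\end{proof}

\section{Wandering Fatou components}

\noindent
Let $A,F,W,\eta$ be as in Theorem \ref{t:model}. Let $g$ be an endomorphism of a $d$-dimensional manifold. By a \emph{copy of the model} for $g$, we mean a chart containing $A\cup F(A)$ in which $\lvert g-F\rvert<\eta$ on $A$. We say that $g$ \emph{captures} a point $x$ if the forward orbit of $x$ enters the set $W$ of such a copy. This is an open condition on $(x,g)$.

\begin{lemma} \label{l:wandering}
A captured point $x$ lies in a wandering Fatou component, all of whose points have the same $\omega$-limit set, contained in $A$.
\end{lemma}

\begin{proof}
The orbit of $x$ lies in the Fatou set by Theorem \ref{t:model}(b) and Montel's theorem. Let $V_n$ be the component containing $g^n(x)$. Since $\operatorname{diam}g^l(W)\to0$, the identity theorem shows that every limit map of the iterates on $V_n$ is a constant in $A$. Thus any two orbits starting in $V_n$ are asymptotic. If $V_n=V_{n+k}$ with $k\geq1$, then $g^l(x)$ and $g^{l+k}(x)$ lie in the same component of $A$ for all large $l$. This contradicts Theorem \ref{t:model}(b).
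\end{proof}

Now let $X$ be a Stein manifold with the density property, so $d=\dim X\geq2$. We use the Anders\'en-Lempert theorem in the following form (see \cite{FR} and \cite[Theorem 4.10.5]{Forstneric}). Let $\Phi_t$, $t\in[0,1]$, be a smooth isotopy of injective holomorphic maps near a compact set $L\subset X$, with $\Phi_0$ the inclusion and every $\Phi_t(L)$ holomorphically convex. Then $\Phi_1$ can be approximated by automorphisms of $X$, uniformly on a neighbourhood of $L$.

\begin{lemma} \label{l:insert}
Let $f\in\Aut X$, let $K\subset X$ be compact and holomorphically convex, and suppose that the forward orbit of $x$ is not contained in $K$. Then there are automorphisms $g$, arbitrarily close to $f$ on $K$, that capture $x$. The copy of the model can be placed outside any given compact set. If the backward orbit of $x$ is not contained in $f(K)$, then $g^{-1}$ can be made to capture $x$ as well.
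\end{lemma}

\begin{proof}
We prove the last statement. The others follow by omitting the primed objects. Let $y$ be the first point of the forward orbit of $x$ outside $K$, and let $y'$ be the first point of the backward orbit outside $f(K)$. Recall that the union of a holomorphically convex compact set and finitely many sufficiently small disjoint closed coordinate balls or polydiscs, centred outside it, is holomorphically convex.

Choose two small disjoint coordinate balls $B,B'$, away from $K\cup f(K)\cup\{y,y'\}$ and the given compact set. After rescaling the coordinates, each contains $A\cup F(A)$. Define a map $\varphi$ as follows.
\begin{itemize}
\item In $B$, it is $F$ near $A$.
\item In $B'$, it is $F^{-1}$ near $F(A)$.
\item It takes a small polydisc about $y$ onto a small polydisc in $W\subset B$.
\item It takes a small polydisc in $W\subset B'$ onto a small polydisc about $y'$.
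\end{itemize}
Since $W\cap F(A)=\varnothing$, the map $\varphi$ is injective and holomorphic near a finite union $P$ of disjoint closed polydiscs, with $P\cap K=\varnothing$ and $\varphi(P)\cap f(K)=\varnothing$. By Theorem \ref{t:model}(a) and the Oka-Weil theorem, $K\cup P$ and $f(K)\cup\varphi(P)$ are holomorphically convex.

The embeddings $f|_P$ and $\varphi$ are isotopic in $X\setminus f(K)$, which is connected because $d\geq2$. Indeed, shrink the polydiscs towards their centres, move the small polydiscs to their new positions, keeping them disjoint and adjusting their parametrisations, and expand them again. The union with $f(K)$ remains holomorphically convex throughout. The Anders\'en-Lempert theorem gives $h\in\Aut X$ close to the identity near $f(K)$ and close to $\varphi f^{-1}$ near $f(P)$. Take $g=hf$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:insert}, applied with $x\notin K$, the automorphisms with a copy of the model outside a given compact set form a dense open set. By Lemma \ref{l:wandering}, they have wandering components.

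(a) Exhaust $X$ by compact sets. A generic $f$ has a copy of the model outside each of them. The corresponding wandering components have infinitely many different $\omega$-limit sets, so they lie in infinitely many orbits. Captured points lie in $\rne(f)\setminus\bas(f)$.

(b) We use a Baire argument of the kind employed in \cite{AL2023}. Let $(V_n)$ be a countable basis for the topology of $X$, and let $S_n$ be the open set of automorphisms that capture a point of $V_n$. A generic $f$ lies in no $\partial S_n$. Suppose that $V_n$ meets $J_f^+$. By Montel's theorem, for every compact $K$, some forward orbit starting in $V_n$ leaves $K$. By Lemma \ref{l:insert}, $f\in\overline{S_n}$, so $f\in S_n$. Hence $J_f^+\subset\overline{\wan(f)}$. Since $\wan(f)$ is a union of Fatou components, its boundary is $J_f^+$.

(c) Let $S_n'$ be the open set of $g$ such that $g$ and $g^{-1}$ capture a common point of $V_n$. A generic $f$ lies in no $\partial S_n'$. Suppose that $V_n$ contains a saddle periodic point of $f$. Its stable and unstable manifolds are nonconstant holomorphic images of affine spaces, so they are not relatively compact. By the lambda lemma, $V_n$ contains points whose forward and backward orbits both leave any given compact set (see \cite[Section 6]{AL2023}). By Lemma \ref{l:insert}, $f\in\overline{S_n'}$, so $f\in S_n'$. Thus $J_f^*$ lies in the closure of $\wan(f)\cap\wan(f^{-1})$.

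By \cite[Theorem 1(e,f)]{AL2023}, for generic $f$, the set $J_f^*$ is nonempty and $X\setminus(\bas(f)\cup\bas(f^{-1}))$ is a single chain-recurrence class. This class contains both $J_f$ and $\wan(f)\cap\wan(f^{-1})$. The latter set is disjoint from $J_f$ and $\Omega_f$, and (c) follows.

(d) By the proof of (c), some point is captured by both $f$ and $f^{-1}$. It has a neighbourhood whose points are captured by $g$ and $g^{-1}$ for all $g$ near $f$. This neighbourhood meets no basin of $f$ or $f^{-1}$, and contains no periodic point of any such $g$. Chaos requires periodic points to be dense, so (d) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:endo}]
By Lemma \ref{l:wandering}, it suffices to produce copies of the model, as having one is an open condition.

(a) Let $f$ be an endomorphism of the connected Oka-Stein manifold $X$, and let $K\subset X$ be compact and holomorphically convex. Place $A\cup F(A)$ in a small coordinate ball outside $K$, so that $K\cup A$ is holomorphically convex. The components of $A$ have disjoint contractible neighbourhoods, so there is a continuous map $X\to X$ equal to $f$ near $K$ and to $F$ near $A$. By the Oka property, it can be approximated on $K\cup A$ by endomorphisms.

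(b) By the Oka-Weil theorem, some polynomial map $P$ satisfies $\lvert P-F\rvert<\eta$ on $A$. For $k>\deg P$ and small $c\neq0$, so does $P+c(z_1^k,\ldots,z_d^k)$, and this map extends to an endomorphism of $\mathbb P^d$ of degree $k$.
\end{proof}

\section{Open problems}
\label{sec:open}

\noindent
Theorem \ref{t:main}(d) shows that there is no closing lemma for chain-recurrent points, even for generic automorphisms. It does not decide the closing lemma for non-wandering points, or the generic equality $J_f^*=J_f$. By \cite{AL2020} and \cite[Section 8]{AL2023}, a counterexample would require non-wandering points that are not tame, and we have not constructed such points.

We also do not know whether $\nrc(f)=\wan(f)$ for generic $f$, that is, whether every periodic Fatou component lies in the basin of an attracting cycle.

Finally, the letter $N$ has nonconstant derivative, and we need this in \eqref{e:average} to cancel dilation errors. As a result, $F$ cannot be approximated by maps with constant Jacobian. Our proof therefore leaves open whether wandering Fatou components can persist on an open set of polynomial automorphisms of $\C^2$.

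\end{document}
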